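\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{proof}{{\it Proof:\/}}{$\Box$\vskip 0.08in}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}

\title{Concordant positive knots with generic Alexander polynomial are isotopic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf Abstract.} Call an Alexander polynomial generic if it is irreducible,
it is not monic, and no quotient of two distinct roots is a root of unity.
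We prove that a positive knot with generic Alexander polynomial is the only
positive knot in its smooth concordance class. Moreover, two positive or
alternating knots with generic Alexander polynomials are topologically
concordant only if they are isotopic.
\vskip 0.3in

Nontrivial positive knots have negative signature \cite{P}, so the unknot is
the only positive knot in its concordance class. It is conjectured that no
smooth concordance class contains two positive knots (see \cite{Bo}).
Litherland \cite{Li} proved that distinct torus knots are not concordant.
Stoimenow \cite{S} showed that a concordance class contains only finitely
many special alternating knots, and Baader, Dehornoy and Liechti
\cite{B-D-L} extended this to all positive knots. Baker \cite{Ba} observed
that for fibered knots the conjecture would follow from the slice-ribbon
conjecture. Boninger \cite{Bo} proved that concordant positive knots with
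$|\sigma|\geq 2g-2$ have isomorphic rational Alexander modules.

We prove the conjecture under a condition on the Alexander polynomial
$\Delta$ alone. We say that $\Delta$ is {\it generic} if it is irreducible
over $\Q$, its leading coefficient is not $\pm1$, and no quotient of two
distinct roots is a root of unity. For example, a non-monic $\Delta$ of
degree $2g$ is generic if its Galois group has the largest possible order,
$2^gg!$. The proof applies to Cromwell's homogeneous knots \cite{Cr}, which
include all positive and all alternating knots. Knots are oriented.

\begin{theorem}\label{main}
Let $K_0$ and $K_1$ be homogeneous knots such that $\Delta_{K_0}$ is generic
and $g(K_1)\leq g(K_0)$. If $K_0$ and $K_1$ are topologically (locally
flatly) concordant, then they are isotopic.
\end{theorem}

We map both knot groups to a quotient $\Gamma$ of the group of the
concordance, and show that they embed as conjugate subgroups. First we prove
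that a metabelian Alexander module has very few submodules
(Lemma \ref{length}). The duality theorem of Cochran, Orr and Teichner
\cite{C-O-T} then identifies the twisted homology of the two Seifert surfaces
(Lemma \ref{graph}). This writes each loop on one surface as a possibly
infinite word in the loops on the other, and Lemmas
\ref{lattice}--\ref{classes} control these words. The nested sets in the
last part are modelled on the theory of almost invariant sets \cite{D-D}.
The use of an ordering of the group was suggested by \cite{Mi}, and
Lemma \ref{lattice} by the tidy subgroups of \cite{W}.

For a homogeneous diagram, Seifert's algorithm gives a surface of genus
$\frac12\deg\Delta$ \cite{Cr}, whose complement is a handlebody. By the
Fox--Milnor condition $\Delta_{K_0}$ divides $\Delta_{K_1}$. So the two knots
have the same polynomial $\Delta$ and the same genus $g$.

Consider first one of the knots, with group $\pi$, meridian $t$ and longitude
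$\ell$. The commutator subgroup is
$$\pi'=\cdots *_{F_{-1}}H_{-1}*_{F_0}H_0*_{F_1}H_1*_{F_2}\cdots,$$
where $F_j=t^jF_0t^{-j}$ and $H_j=t^jH_0t^{-j}$ are the groups of the lifts of
the surface and of its complement. They are free of rank $2g$. We fix bases,
geometric for $F_j$ and compatible with $t$. Since the Seifert matrix is
nonsingular, the abelianizations $\Lambda_j$ of $F_j$ and $L_j$ of $H_j$
embed in the Alexander module $A$. The subgroups $A_{\leq j}=\sum_{i<j}L_i$
and $A_{\geq j}=\sum_{i\geq j}L_i$ intersect in $\Lambda_j$. As $\Delta$ is
generic, every $t^n$ with $n\neq0$ acts irreducibly on $A\otimes\Q$.

Let $J$ and $J'$ be the Fox Jacobians of $F_0\to H_0$ and $F_1\to H_0$. Let
$\tau\in\Z[L_0]$ be the determinant of the abelianization of $J$. By duality,
that of $J'$ is $\tau^*$ up to a unit, where $*$ inverts group elements and
conjugates coefficients. We use the following result of Juh\'asz, K\'alm\'an
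and Rasmussen \cite[Theorem 1.1, the discussion following it, and
Sections 2--3]{J-K-R}.

\begin{quote}
Up to a unit, $\tau$ is the sum of all lattice points of a convex polytope
$\Pi$. The sutured Floer homology of the complement of the surface is $\Z$
at each of these points and zero elsewhere. The polytope is a product, with
one factor for each special alternating block of the diagram. A block is
given by a plane graph with black and white vertices. Its factor lies in the
space spanned by the regions, and its lattice points are the hypertrees of
the hypergraph formed by the black vertices and the regions. The white
vertices give the opposite polytope.
\end{quote}

The hypertrees are the integer bases of a polymatroid. The rank of a set of
regions is the number of black vertices on them, minus the number of
components of the hypergraph which they form. In particular, each edge of
$\Pi$ is parallel to the difference $r-r'$ of two regions of one block. We
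call these differences {\it edge vectors}.

\begin{lemma}\label{polytope}
\begin{itemize}
\item[(a)] For $j=0,1$, the lattice points of $\Pi$ represent each element of
$L_0/\Lambda_j$ exactly once.
\item[(b)] For $j=0,1$, each irreducible factor of $\tau$ in $\C[L_0]$ vanishes
at a character which is trivial on $\Lambda_j$ and is a simple zero of $\tau$.
\item[(c)] For $n\neq0$, the polynomials $\tau\tau^*$ and $t^n(\tau\tau^*)$ are
coprime in $\C[M]$ for every lattice $M\subset A\otimes\Q$ containing
$L_0+L_n$.
\item[(d)] Let $\xi:L_0\to\Q$ be a homomorphism which is nonzero on all edge
vectors, and call its values heights. Then $J$ and $J'$ are invertible over
the Novikov ring of formal sums of elements of $H_0$ with finitely many terms
below each height. In $K_1$ of this ring each of them is, up to $\pm H_0$, an
alternating product of matrices $1-\phi$, where all terms of $\phi$ have
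positive height.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $\chi\neq1$ be a character of $L_0/\Lambda_0$. The identity
$\sum_x(\partial s/\partial x)(x-1)=s-1$ shows that $J$ is singular at $\chi$.
Hence $\tau$ maps to a multiple of the sum of all elements of $L_0/\Lambda_0$.
The order of this group is $\tau(1)$, so the multiple is $1$. For $\Lambda_1$
use $J'$.

(b) Let $\tau=qf$ with $q$ irreducible. Choose an invariant derivation $D$ of
the character torus such that $Dq$ is not proportional to $q$. Choose
$c\in\C$ so that $h=f\cdot(Dq-cq)$ vanishes at $1$. The polynomial $h$ is
nonzero and supported in $\Pi$. By (a), $h(\chi)\neq0$ for some character
$\chi$ of $L_0/\Lambda_j$. Then $\chi\neq1$, so $\tau(\chi)=0$. As
$f(\chi)\neq0$, we get $q(\chi)=0$ and $Dq(\chi)\neq0$.

(c) We may take $n>0$. Let $q$ be a common irreducible factor, and suppose
first that its Newton polytope has dimension at least two. We claim that
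$q\in\C[L_0]$ up to a unit. We may assume that $q$ divides $\tau$. Take an
edge of its polytope, parallel to an edge vector $y$. Translating $q$ by a
character of $M$ which is trivial on $L_0+(M\cap\Q y)$ gives a factor of
$\tau$ with a proportional edge polynomial. The edge polynomials
$1+y+\dots+y^m$ of $\tau$ are squarefree, so the translate is proportional
to $q$. Two non-parallel edge vectors span a direct summand of $L_0$.
Therefore the characters obtained from two non-parallel edges generate the
dual of $M/L_0$, and the claim follows. Likewise $q\in\C[L_n]$ up to a unit.
Thus we can take $q\in\C[\Lambda_1]$, which contradicts (b).

Otherwise $q$ is a binomial, parallel to $y$ and to $t^ny'$ for some edge
vectors $y=r-r'$ and $y'$. A line parallel to $y$ then never contains exactly
one lattice point of $\Pi$. It follows that $r$ and $r'$ share a black vertex,
since otherwise some hypertree maximizes both coordinates. Similarly they
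share a white vertex. Split this white vertex so as to merge $r$ and $r'$.
This cuts the surface of the block along an arc, and restricts its Seifert
form to $\ker y$. By the formula for the rank, the new hypertrees are obtained
from the old ones by adding the two coordinates. So they correspond to the
lines parallel to $y$ through the old ones. The number of hypertrees is the
absolute determinant of the Seifert form, and the Seifert matrix of the knot
is block triangular. If $\beta$ is the quadratic form of the inverse Seifert
matrix, Cramer's rule now gives $0<|\beta(y)|\leq\frac12$. The same holds
for $y'$.

Write $cy=c't^ny'$ with coprime integers $c,c'$. This element lies in
$\Lambda_1\cap\Lambda_n$, so $c\beta(y)$ and $c'\beta(y')$ are integers. The
form $\beta$ is $t$-invariant on $A\otimes\Q$. Hence
$c^2\beta(y)=c'^2\beta(y')$ is a nonzero multiple of $cc'$. But its square is
at most $(cc')^2/4$, a contradiction.

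(d) Scale $\xi$ to be integral. By \cite[Theorem 4.11]{Ju-2} it is dual to a
surface $X$ which decomposes the sutured handlebody into a taut sutured
manifold whose Floer homology is that of an extreme face of $\Pi$ in the
direction $\xi$. The face is a vertex, so this homology is $\Z$, and the
decomposed manifold is a product \cite[Theorem 9.7]{Ju-1}. Let $\Sigma$ be
the copy of the Seifert surface on the bottom of the handlebody. The product
retracts onto the union of $\Sigma$, cut open, and one copy of $X$. By the
Mayer--Vietoris argument, the twisted chain complex of the handlebody relative
to $\Sigma$ is equivalent to the cone of a map $1-\phi$ on the complex of
$(X,X\cap\Sigma)$. Here $\phi$ comes from the other copy of $X$ and shifts
heights by one. Replacing $\xi$ by $-\xi$ in the choice of $X$ if necessary,
we make the shift positive. The equivalence is simple because $H_0$ is free.
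The same argument applies to the top of the handlebody.
\end{proof}

For a group $P$ let $I_P\subset\C P$ be the augmentation ideal. In a module
of the form $k\otimes_PI_P$ we write $dx=1\otimes(x-1)$, and we define
$\partial$ by $\partial\,dx=x-1$. Thus $d(xy)=dx+x\,dy$.

\begin{lemma}\label{length}
Let $B\supset A$ be a $\Z[t^{\pm1}]$-module which is killed by a power of
$\Delta$ and is a torsion-free group of finite rank. Let $k\supset\C$ be a
field with an automorphism $t$ fixing $\C$, and let $k(B)$ be the field of
fractions of $k[B]$. Then $U=k(B)\otimes_{\pi'}I_{\pi'}$, with its semilinear
action of $t$, has length at most three.
\end{lemma}
\begin{proof}
The matrices $J$ and $J'$ are invertible over $k(B)$, so the basis of any
$F_j$ or $H_j$ gives a basis of $U$. It suffices to show that an invariant
subspace $P$ with $d\ell\in P\subset\ker\partial$ has dimension $r=1$ or
$r=2g-1$.

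Let $p$ be the Pl\"ucker vector of $P$ in the basis from $F_0$. Normalize it
to have coprime polynomial entries and to have $0$ in its support. The
Pl\"ucker vector in the basis from $F_1$ is then $tp$. So
\begin{equation}\label{plucker}
J(p)=\varphi\cdot J'(tp)
\end{equation}
for a rational function $\varphi$ whose zeros and poles are factors of
$\tau\tau^*$. Let $M\subset B$ be generated by $\Lambda_0$ and the support of
$p$. By (\ref{plucker}), $M+L_0=tM+L_0$. Thus the image of $M$ in
$(B/A)\otimes\Q$ is finitely generated and invariant. No root of $\Delta$ is
an algebraic integer, so $M\subset A\otimes\Q$. Also
$M\cap A\subset t^n(M\cap A)+A_{\geq0}$ for all $n>0$, whence
$M\cap A\subset A_{\geq0}$. Similarly $M\cap A\subset A_{\leq 0}$. So
$M\cap A=\Lambda_0$.

Let $\chi$ be a character of $M+L_0$ which is trivial on $\Lambda_0$ but not
on $L_0$. We claim that $(tp)(\chi)\neq0$. By Lemma \ref{polytope}(a), each
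character of $\Lambda_n$ has an extension to $L_n$ at which $t^n\tau$ is
nonzero. So $\chi$ extends to $M+A$, with values in roots of unity, in such a
way that it is trivial on $A_{\leq0}$ and is not a zero of $t^n(\tau\tau^*)$
for any $n\geq1$. If the claim fails, the translates of (\ref{plucker}) show
that $p$ vanishes at all the characters $\chi\circ t^n|_M$, $n\geq1$. The
Zariski closure of a set of torsion points is a finite union of cosets of
subtori \cite{La}. In our case $t$ permutes the tangent spaces of the cosets
of largest dimension. These spaces are rational, and the powers of $t$ act
irreducibly. So the closure is finite or is the whole torus, and the latter
is impossible as $p\neq0$. Hence $\chi|_A$ factors through a finite group
$A/NA$ and is periodic under $t$. Being trivial on $A_{\leq0}$, it is trivial.
This contradiction proves the claim.

Let $m$ be the order of vanishing of $p$ at $\chi$, and let $w(\eta)$ be its
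leading form, where $\eta\in{\rm Hom}(\Lambda_0,\C)$. At $\chi$ the linear term
of $\partial$ is $\eta$. The linear term of $d\ell$ is the vector
$\eta^\sharp$ dual to $\eta$ under the intersection form of the surface.
Therefore
\begin{equation}\label{koszul}
\eta^\sharp\wedge w(\eta)=0,\qquad \iota_\eta w(\eta)=0.
\end{equation}
In particular $m\geq1$.

Now fix an irreducible factor $q$ of $\tau$ in $\C[M+L_0]$. At every unitary
character which is a zero of $q$ and a simple zero of $\tau$, the only factors
of $\tau\tau^*$ that vanish are $q$ and $q^*$. So $\varphi$ has the same order
$e$ at all these characters. By Lemma \ref{polytope}(b) we can take $\chi$ to
be one of them. Since $(tp)(\chi)\neq0$ and $\det J'$ has a simple zero,
$J'(tp)$ has order at most one at $\chi$. So (\ref{plucker}) gives
$e\geq m-1\geq0$. Exchanging $F_0$ and $F_1$ gives $e\leq0$. Hence $m=1$.

By exactness of the Koszul complex, $w=\eta^\sharp\wedge a$ with $a$ constant.
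The second equation in (\ref{koszul}) says that $a$ is killed by all operators
$\eta^\sharp\wedge\iota_\eta$, and these span the symplectic Lie algebra. So
$a$ is a multiple of $\omega^i$, where $\omega$ is the symplectic bivector and
$r=2i+1$. But $w$ satisfies the Pl\"ucker relations, and
$\eta^\sharp\wedge\omega^i$ is nonzero and decomposable only for $i=0$ and
$i=g-1$.
\end{proof}

We turn to the concordance. Objects belonging to $K_i$ carry a superscript
$i$. Let $W$ be the exterior of the concordance. We join the base points along
the concordance, so that the two knots have the same $t$ and $\ell$ in
$\pi_1W$. Let $\widetilde W$ be the infinite cyclic cover, and let $N_c$ be
the largest torsion-free nilpotent quotient of $\pi_1\widetilde W$ of class at
most $c$. Let $G$ be the image of $\pi_1\widetilde W$ in $\prod_cN_c$, and put
$\Gamma=G\rtimes\langle t\rangle$.

The kernel of $(A^0\oplus A^1)\otimes\Q\to N_1\otimes\Q$ is a metabolizer of
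the Blanchfield form, and each summand is simple. So the two summands embed,
with the same image. Let $B$ be the image of $N_1$ in the $\Delta$-primary
part of $N_1\otimes\Q$, and let $G_B$ be the kernel of $G\to B$. The element
$\ell$ defines a nonzero $t$-invariant vector in $\bigwedge^2(N_1\otimes\Q)$.
It is not in the image of $H_2(\widetilde W;\Q)$, a finite-dimensional space
on which $t-1$ is invertible. Therefore
\begin{equation}\label{ell}
\mbox{$\ell$ is central and of infinite order in }N_2\rtimes\langle t\rangle .
\end{equation}

The group $G$ is bi-orderable. For any bi-ordering, the formal sums with
well-ordered support form a skew field $\C((G))$. Let $\cD$ be the skew
subfield generated by $\C G$. It does not depend on the ordering \cite{Hu},
so $t$ acts on it. For a subgroup $S$, the skew subfield $\cD_S$ generated by
$\C S$ consists of sums supported in $S$. If $G/S$ is torsion-free abelian,
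then $\cD$ is the Ore field of the crossed product $\cD_S*(G/S)$. Finally,
$\cD$ embeds over $\C G$ in an ultraproduct of the Ore fields $\cD_c$ of
$\C N_c$ \cite{Ja}.

\begin{lemma}\label{valuation}
The skew field $\cD$ has a $t$-invariant valuation whose graded ring is
commutative and whose residue field is $k(B)$, with $k$ as in
Lemma \ref{length}. On $\C G$ the residue map is induced by $G\to B$. The
value of an element of $\cD_{G_B}*B$ is the least value of its coefficients.
The same holds for each $\cD_c$.
\end{lemma}
\begin{proof}
Filter the kernel of $N_c\to B$ by its intersections with the rational lower
central series of $N_c$, and give $x-1$ weight $3^j$ when $x$ lies in the
$j$-th term. By the Jennings--Quillen theorem for $N$-series (see \cite{Ma}),
the resulting filtration of the group algebra of the kernel is separated, and
its graded ring is the enveloping algebra of the graded Lie algebra. As
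$3^{i+j}>3^i+3^j$, this Lie algebra is abelian. Moreover $N_c$ acts trivially
on it. We obtain a valuation on the Ore field of the kernel. Passing to the
ultraproduct gives one on $\cD_{G_B}$. Extend these to the crossed products
with $B$ by taking the least value of the coefficients, and then to fractions.
\end{proof}

\begin{lemma}\label{graph}
The natural maps of $\cD\otimes I_{F^i_j}$ and $\cD\otimes I_{H^i_j}$ to
$\cD\otimes_GI_G$, for $i=0,1$ and $j\in\Z$, are injective and all have the
same image $V$.
\end{lemma}
\begin{proof}
The Jacobians are invertible over the valuation rings of
Lemma \ref{valuation}, so it suffices to consider $F^0_0$ and $F^1_0$.
Fix $c\geq2$ and put $U^i=\cD_c\otimes I_{F^i_0}$. Reduction to the residue
field preserves the dimensions of invariant subspaces. So $U^i$ has length at
most three, by Lemma \ref{length}. By (\ref{ell}),
$U^i=M^i\oplus\cD_c\,d\ell$, where $M^i=\ker\partial$. Thus $M^i$ has dimension
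$2g-1$ and length at most two.

The module $M^i$ is the first homology of the exterior of $K_i$ with
coefficients in $\cD_c[t^{\pm1}]$. The boundary torus is acyclic by
(\ref{ell}). So the first homology of $\partial W$ is $M^0\oplus M^1$, and this
sum is orthogonal for the nonsingular linking form. As $W$ is a slice disk
exterior, the kernel of the map to the homology of $W$ is self-annihilating
\cite[Theorem 4.4]{C-O-T}. Let $P$ be its intersection with $M^i$. If $P\neq0$,
then $0\subset P\subset P^\perp\subset M^i$ is a strict chain, because
$\dim M^i$ is odd. This is impossible. Hence $U^i$ embeds in
$\cD_c\otimes I_{\pi_1\widetilde W}$.

We check that $U^i$ still embeds in $\cD_c\otimes_GI_G$. Let $\cO$ be the ring
of the discrete valuation on $\cD_c$ given by the powers of $I_{N_c}$, and let
$\mathfrak m$ be its maximal ideal. The $\cO$-span $\mathcal L$ of all $dx$,
$x\in\pi_1\widetilde W$, is finitely generated over the Noetherian ring
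$\cO[t^{\pm1}]$. If $x$ is trivial in $G$, then $x-1$ lies in all powers of
the augmentation ideal. So $dx$ lies in $\bigcap_n\mathfrak m^n\mathcal L$,
which is an invariant $\cD_c$-subspace. Its intersection with $U^i$ is
finitely generated over $\cO[t^{\pm1}]$. The Jacobians are invertible over
$\cO$, since they reduce to Seifert matrices, so $t$ preserves the lattice
$\cO\otimes I_{F_0^i}$. The intersection is therefore a bounded subspace, and
so it is zero. This gives the embedding. A linear relation over $\cD$ would
give one over some $\cD_c$, so injectivity follows.

The union of the two Seifert surfaces bounds a compact oriented 3-manifold
mapping to $\widetilde W$. By duality, half of its first homology with
coefficients in $\cD$ dies there. This homology is the sum of the two spaces
$\ker\partial$. Both embed, so they have the same image. The remaining
generator $d\ell$ is common to the two surfaces.
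\end{proof}

Choose $\xi:B\to\Q$ which is nonzero on $t^jy$ for all $j\in\Z$ and all edge
vectors $y$ of $\Pi^0$ and $\Pi^1$. To see that $\xi$ exists, let $m$ be the
number of edge vectors. Take a large prime $p$ which splits completely in the
splitting field of $\Delta(t^m)$. Modulo $p$ the order of $t$ on $A$ divides
$(p-1)/m$. So the vectors $t^jy$ have fewer than $p$ residues, all nonzero,
and some linear form is nonzero on all of them. Lift it and extend it to $B$.

We regard $\xi$ as a {\it height} on $G$, and fix a bi-ordering of $G$ which
refines it. A formal sum is {\it height-finite} if it has finitely many terms
below each height. Put $R=\cD_{\ker\xi}*\xi(G)\subset\cD$. The {\it degree}
of an element of $R$ is the difference between its largest and smallest
heights. The ring $R$ is an increasing union of skew Laurent polynomial rings.
Thus finitely presented torsion $R$-modules form an abelian category. Each of
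them has an {\it order}, the Dieudonn\'e determinant of a square presentation
matrix. The order is represented by an element of $R$, is multiplicative in
exact sequences, and has positive degree unless the module is zero. We extract
two invariants from it.

The {\it reduction} of a module is the residue in $k(B)$ of its order, after
the order has been scaled by $\cD_{G_B}$ to have value zero. It is a Laurent
polynomial over $k(B\cap\ker\xi)$, defined up to units. It is multiplicative,
and its degree is at most that of the order.

For the second invariant, fix an injective homomorphism $\eta:B\to\R$. For
real $s$, the minimum of $\eta+s\xi$ on the support is a valuation $v_s$ on
$\cD_{G_B}*B$, and so on $\cD$. If $a$ is the order of a module, the function
$s\mapsto v_s(a)$ is concave and piecewise linear, and it is affine only for
the zero module. At each corner, the kernel of $\eta+s\xi$ is a line in
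$B\otimes\Q$. We call these lines the {\it directions} of the module. If $a$
is written as a quotient of two elements of $\cD_{G_B}*B$, each direction is
spanned by a difference of two points in one of their supports. In a short
exact sequence, the directions of the middle term are those of the two other
terms together.

Let $\cE_j$ and $\cH_j$ be the $R$-spans of $dF_j$ and $dH_j$ in $V$. Let
$Y_{a,b}$ be the group generated by the $H_j$ with $a\leq j<b$, and let
$\cN_{a,b}$ be the sum of the corresponding $\cH_j$. Choose a finitely
generated subgroup $S\subset G$ containing $F^0_0$ and $F^1_0$, such that the
matrix which relates their two bases of $V$ has entries in $\cD_S$.

\begin{lemma}\label{lattice}
Both knot groups embed in $\Gamma$. Let $G^0,G^1\subset G$ be their commutator
subgroups. There is an $n$ such that, for all $j$,
$$t^jSt^{-j}\cap G^1\subset Y^1_{j-n,j+n}\qquad\mbox{and}\qquad
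\cE^1_j\subset\cN^0_{j-n,j+n}.$$
\end{lemma}
\begin{proof}
Consider one knot. The modules $\cH_j/\cE_j$ and $\cH_j/\cE_{j+1}$ have
reductions $t^j\tau$ and $t^j\tau^*$. Lemma \ref{polytope}(d), applied to
$\pm\xi\circ t^j$, shows that their degrees do not drop under reduction. The
same is then true of their subquotients. The module
$\cN_{a,b}/\bigcap_{a\leq j\leq b}\cE_j$ is filtered by such subquotients. So
each of its nonzero subquotients has a reduction of positive degree, which
divides a power of $\prod_{a\leq j<b}t^j(\tau\tau^*)$. By
Lemma \ref{polytope}(c), the modules for the intervals $[a,j]$ and $[j,b]$ have
no nonzero subquotient in common. Hence, for $a<j<b$,
\begin{equation}\label{tidy}
\cN_{a,j}\cap\cN_{j,b}=\cE_j,\qquad \cE_j\subset\cE_a+\cE_b .
\end{equation}

Write an element of $\C G\otimes_{\pi'}I_{\pi'}$ as $z_a+\dots+z_b$, with
$z_j\in\C G\otimes I_{H_j}$ and $a<b$. Suppose that its image lies in
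$\cN_{a,b}$. By (\ref{tidy}), $z_b\in\cE_b$. The coordinates of $z_b$ in the
basis from $F_b$ then lie in $R$. By Lemma \ref{polytope}(d) they are
height-finite, so they lie in $\C G$. Thus $z_b$ can be absorbed into
$z_{b-1}$. The same argument works at the other end. By induction,
$\C G\otimes_{\pi'}I_{\pi'}$ embeds in $V$, and the preimage of $\cN_{a,b}$ is
the $\C G$-span of $dY_{a,b}$.

Let $N$ be the kernel of $\pi'\to G$. The map $x\mapsto dx$ embeds $H_1(N;\C)$
in $\C G\otimes_{\pi'}I_{\pi'}$, and its image in $V$ is zero. So
$H_1(N;\C)=0$. For the same reason the free groups $N\cap H_j$ are trivial.
Thus $N$ acts freely on the Bass--Serre tree. It is free, and hence trivial.
It also follows that an element $x\in\pi'$ with $dx\in\cN_{a,b}$ lies in
$Y_{a,b}$, as one sees by mapping $dx$ to $x-1\in\C[G/Y_{a,b}]$.

Choose a $\cD$-linear retraction of $\cD\otimes_GI_G$ onto $V$. Apply it to
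$dx$ for the generators $x$ of $S$, among which we include the basis of
$F^1_0$. Express the results in the bases from $F^0_0$ and $F^1_0$, and choose
a common left denominator in $\cD_{G_B}*B$ for all the coordinates. Write also
the determinants of the four Jacobians as fractions. Let $\mathcal Y$ be the
finite set of lines spanned by differences within the supports of these
numerators and denominators. No line in $B\otimes\Q$ is periodic under $t$.
So there is an $n$ with $\mathcal Y\cap t^m\mathcal Y=\emptyset$ for
$|m|\geq n$.

For $x\in S\cap G^1$, the image of $R\,dx$ in $V/\cN^1_{-n,n}$ has its
directions in $\mathcal Y$, since $x\in S$. It also has them in
$\bigcup_{|m|\geq n}t^m\mathcal Y$, since $x\in G^1$. So it is zero, and
$x\in Y^1_{-n,n}$. Conjugation by $t^j$ gives the first inclusion. The image of
$\cE^1_j$ in $V/\cN^0_{j-n,j+n}$ has its directions in $t^j\mathcal Y$. By the
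second part of (\ref{tidy}), it also has them in
$t^{j-n}\mathcal Y\cup t^{j+n}\mathcal Y$. So it is zero too.
\end{proof}

We note that both knots are hyperbolic. They are not torus knots, since
$\Delta$ is not monic. The group of a companion with winding number zero would
embed in $G$, but a nontrivial knot group is not residually nilpotent. Suppose
that $K'$ is a companion with winding number $w\neq0$. Schubert's genus formula
and $\deg\Delta=2g$ give $\deg\Delta_{K'}=2g(K')$. So
$\Delta(t)=\Delta_{K'}(t^w)$ by irreducibility, and $|w|=1$ by genericity. Then
$g=g(K')$, and Schubert's formula shows that the pattern is trivial.

The knots are not fibered, so their minimal genus Seifert surfaces are
quasi-Fuchsian \cite{F}. We need two consequences. First, the only parabolic
elements of $F_0$ are the conjugates in $F_0$ of the powers of $\ell$. Second,
a subgroup which fixes a sufficiently long path in the Bass--Serre tree is
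conjugate into $\langle\ell\rangle$. Indeed, a closed geodesic meets a fixed
compact part of the knot complement, so its axis lies in boundedly many
translates of the convex hull of the limit set of $F_0$.

Let $T_j$ be the forest with vertex set $G$ and edges $(x,xs)$, where $s$ runs
through the basis of $F^0_j$. Identify the edge $(x,xs)$ with $x\,ds$, and
give it height $\xi(x)$. Every $z\in\C((G))\otimes_\cD V$ then becomes a
possibly infinite 1-chain $z_j$ on $T_j$.

\begin{lemma}\label{flux}
Given $j$ and $C$, there is a $C'$ with the following property. Let $w$ be a
combination of the basis vectors from the groups $H^0_i$, $j-n\leq i<j+n$,
with coefficients in $\C((G))$ supported at heights in $[-C,C]$. Suppose that
$\partial w$ lies in $\C G$ and has nonzero augmentation. Then $w_j$ has
infinitely many edges of height at most $C'$.
\end{lemma}
\begin{proof}
Let $\rho$ be the homomorphism from $\C G$ to polynomials in rational powers
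of a variable $X$ given by $\rho(x)=X^{\xi(x)}$. Let $e$ generate
$\xi(F^0_j)$. Define a linear form $b$ on $V$ by choosing, for each basis
element $s$ of $F^0_j$, a value $b(ds)\in\C G$ with
$(X^e-1)\rho(b(ds))=\rho(s-1)$. Put $\cN=\cN^0_{j-n,j+n}$. The right module
${\rm Hom}(\cE^0_j,R)/{\rm Hom}(\cN,R)$ has the same order as $\cN/\cE_j^0$.
Let $aR$ be the annihilator of $b$ in it, where $a$ has value zero. Then
$b(\cN)a\subset R$. The residue of $a$ divides a product $\Theta$ of
translates of $\tau^0$ and $(\tau^0)^*$, and $\Theta(1)\neq0$.

Suppose that the part $z$ of $w_j$ of height at most $C'$ is finite. The
heights in $b(w)a$ are bounded independently of $w$ and $C'$. So $b(z)a$ has
no terms of height between $C_1$ and $C'-C_1$, for a constant $C_1$
independent of $w$ and $C'$. Take residues, multiply by the cofactor of the
residue of $a$ in $\Theta$, and apply $\rho$. After enlarging $C_1$, we find
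the same gap in $\rho(b(z))\rho(\Theta)$. Let $Q$ be the part of this
polynomial below the gap. We have $(X^e-1)\rho(b(z))=\rho(\partial z)$, and
$\partial z$ differs from $\partial w$ only at heights near $C'$. For large
$C'$ it follows that $(X^e-1)Q=\rho(\partial w)\rho(\Theta)$. This is false
at $X=1$.
\end{proof}

Let $\cB$ be the set of functions $f:G\to\C$ such that
\begin{equation}\label{cocycle}
b_f(s)=\sum_{x\in G}\bigl(f(xs)-f(x)\bigr)x^{-1}
\end{equation}
lies in $\C((G))$ for every $s\in G$. It is an algebra under pointwise
multiplication. The map $f\mapsto b_f$ identifies $\cB$, modulo constants, with
the cocycles of $G$ in $\C((G))$, that is, with the $\cD$-linear maps
$\cD\otimes_GI_G\to\C((G))$. The value $f(x)-f(1)$ is the constant term of
$b_f(x)$.

Let $E=\{x\in G:dx\in V\}$. This is a $t$-invariant subgroup containing $G^0$
and $G^1$. For $x,y\in E$ put $[x,y]=dy-dx$. If $\delta f$ denotes the
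coboundary, then for $f\in\cB$ we have
\begin{equation}\label{stokes}
f(y)-f(x)=\langle\delta f,[x,y]_j\rangle ,
\end{equation}
and the sum on the right is finite. By Lemma \ref{graph}, for each edge
$\epsilon$ of $T_j$ there is an $f_\epsilon\in\cB$ which is $0$ and $1$ at the
initial and terminal vertices of $\epsilon$, and whose coboundary vanishes on
all other edges of $T_j$.

The chain $[x,y]_j$ is supported in $E$. For let $\epsilon$ start at
$p\notin E$. Some $f\in\cB$ is constant on the left cosets of $E$, equal to
$1$ at $p$ and to $0$ on $E$. Now (\ref{stokes}) for $ff_\epsilon$ shows that
$\epsilon$ has coefficient zero. From here on we consider only vertices and
edges in $E$.

Applying (\ref{stokes}) to $f_\epsilon^2-f_\epsilon$, we see that $f_\epsilon$
takes only the values $0$ and $1$ on $E$. So $\epsilon$ divides $E$ into two
{\it sides}, and $[x,y]_j$ is the signed sum of the edges which separate $x$
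from $y$. For distinct edges $\epsilon,\epsilon'$ of $T_j$,
\begin{equation}\label{nested}
\parbox{10cm}{the side of $\epsilon$ not containing $\epsilon'$ is disjoint
from the side of $\epsilon'$ not containing $\epsilon$.}
\end{equation}
Indeed, the product of the indicator functions of these sides has zero
coboundary, and it vanishes on $\epsilon$.

Let $c\subset E$ be a left coset of $G^0$. The matrices which relate the
bases from the groups $F^0_j$ and $H^0_j$ are height-finite and supported in
$G^0$. So restricting $[x,y]_j$ to $c$ defines a vector $[x,y]^c$ which does
not depend on $j$. Say that $x$ and $y$ are in the same {\it $c$-class} if
$[x,y]^c=0$. A point of $c$ is alone in its class, because its indicator
function lies in $\cB$. Every other class is a union of left cosets of $G^0$.
By a {\it cusp} we mean a left coset of $\langle\ell\rangle$ in $G^1$.

\begin{lemma}\label{classes}
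The intersection of a $c$-class with $G^1$ either lies in one cusp or contains
all cusps but at most one.
\end{lemma}
\begin{proof}
Let $\cA$ be the class. We may assume that it is disjoint from $c$. Take
$p\in c$ and $x\in\cA$. The chain $[p,x]^c_j$ does not depend on $x$, and
changing $p$ changes it by a height-finite chain. Let $h_j\in\R\cup\{\infty\}$
be the infimum of the heights below which it has infinitely many edges.

Suppose that $x\in\cA$ and $xs\notin\cA$, where $s\in G^1$. Some edge
$\epsilon$ of $T_j$ in $c$ separates $x$ from $xs$. Take for $p$ its endpoint
on the side of $x$. By (\ref{nested}), every edge which separates $p$ from $x$
also separates $xs$ from $x$. Therefore
\begin{equation}\label{sub}
[p,x]^c_j\mbox{ is a subchain of }[xs,x]_j,\quad\mbox{and so}\quad
\xi(x)\leq h_j+C(s,j).
\end{equation}

Suppose further that $s^{\pm1}$ is in the basis of $F^1_j$. By
Lemma \ref{lattice}, $[xs,x]^c$ is represented by a chain $w$ in $c$, made of
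edges from the bases of $H^0_i$, $j-n\leq i<j+n$, at heights a bounded distance
from $\xi(x)$. Let $f\in\cB$ be whichever of $f_\epsilon$ and $1-f_\epsilon$
equals $1$ at $x$. Let $w'$ be the part of $w$ formed by the edges at whose
terminal vertex $f=1$. If $u\in\cB$ has coboundary on $T_j$ supported in $c$,
then
$$u(x)=(uf)(x)-(uf)(xs)=\langle\delta(uf),w\rangle
=\langle\delta u,w'\rangle+\sum_i a_iu(p_i).$$
The last sum is finite and comes from the edges of $w$ on which
$\delta f\neq0$. The numbers $a_i$ and the points $p_i\in c$ do not depend on
$u$. Take for $u$ in turn the constant $1$, the indicator functions of the
points of $c$, and the functions $f_{\epsilon'}$. We obtain
$$\sum a_i=1,\qquad \partial w'=-\sum a_ip_i,\qquad w'=\sum a_i[p_i,x]^c .$$
Lemma \ref{flux}, applied to $x^{-1}w'$, now gives $h_j\leq\xi(x)+C'$.

Let $D_j$ be the set of $x\in G^1$ such that exactly one of $x$ and $xs$ lies
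in $\cA$, for some $s$ in the basis of $F^1_j$. We have shown that the heights
in $D_j$ are bounded, and that $h_j$ is finite if $D_j\neq\emptyset$. By
(\ref{sub}), for each $x\in D_j$ the coset $xt^jSt^{-j}$ contains all but
finitely many of the infinitely many edges of our chain below height $h_j+1$.
So this coset does not depend on $x$. By Lemma \ref{lattice}, $D_j$ lies in a
single coset $x_jY^1_{j-n,j+n}$.

Let $f$ now be the indicator function of $\cA$ on $G^1$. We may assume that it
is not constant. We first check that $h_0$ is finite. The preceding argument
applies to any $s\in G^1$ with $x\in\cA$ and $xs\notin\cA$, once $n$ is
enlarged. Indeed, by the coprimality which gave (\ref{tidy}), $ds$ lies in
$\sum_j\cH^1_j$, and it is enough to know that $\cH^1_j$ lies in a module
$\cN$ containing $\cE^0_0$ whose quotient by $\cE^0_0$ has reduction dividing
a product of translates of the polynomials $\tau$ and $\tau^*$. We shall not
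need this extension, however, because we can work in the subgroup
$G^1_\circ$ generated by the $F^1_j$, as we now explain.

If some $D_j$ is nonempty, then $h_j$ is finite. So is every $h_i$, because
the changes of basis are height-finite. If all $D_j$ are empty, then $f$ is
constant on the left cosets of $G^1_\circ$. But $G^1_\circ=G^1$: the boundary
of a handlebody carries its fundamental group, so $F_j$ and $F_{j+1}$ generate
$H_j$. As $f$ is not constant, $h_0$ is finite.

By (\ref{sub}), formula (\ref{cocycle}) now defines a cocycle on $G^1$ with
values in the formal sums whose heights are bounded below. These sums form a
module over the Novikov ring. By Lemma \ref{polytope}(d), the values of the
cocycle on the basis of $F^1_0$ are obtained from its values on the basis of
$F^1_N$ by a fixed height-finite matrix. The heights in $D_0$ and $D_N$ are
bounded, so only finitely many terms of the matrix contribute. Hence
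$D_0\subset D_N\Phi$ for a finite set $\Phi$. It follows that $D_0$ lies in
finitely many right cosets of
$$x_0Y^1_{-n,n}x_0^{-1}\cap x_NY^1_{N-n,N+n}x_N^{-1}.$$
This group preserves two subtrees of the Bass--Serre tree at distance at least
$N-2n$, so it fixes the path between them. For large $N$ it is conjugate into
$\langle\ell\rangle$. Thus $D_0\subset p\langle\ell\rangle\Phi'$ for some
$p\in G^1$ and some finite set $\Phi'$.

Since there are no accidental parabolics, $D_0$ meets each coset of $F^1_0$
other than $pF^1_0$ in a finite set. It meets $pF^1_0$ within a bounded
neighborhood of the cusp $p\langle\ell\rangle$. The Cayley tree of a coset is
the spine of the universal cover of the Seifert surface, and its cusps
correspond to the boundary lines. Remove from this planar tree a finite
subtree, or a neighborhood of the axis of $p\langle\ell\rangle$, which contains
the support of $\delta f$. Then $f$ is constant on each remaining branch. The
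branches are ordered cyclically or like the integers, and two consecutive ones
contain the two ends of a cusp. As $f$ is constant on cusps, it has the same
value on all branches. Every cusp other than $p\langle\ell\rangle$ meets a
branch. So, after subtracting a multiple of the indicator function of
$p\langle\ell\rangle$, we get a function which is constant on all cosets of
$F^1_0$. Its cocycle still has heights bounded below, so it vanishes on $G^1$
by Lemma \ref{polytope}(d). Hence $f$ is constant outside
$p\langle\ell\rangle$.
\end{proof}

{\it Proof of Theorem \ref{main}:\/} Call a coset $c\subset E$ of $G^0$
{\it essential} if each $c$-class meets $G^1$ within one cusp. For
$c\neq c'$, (\ref{nested}) shows that $E$ is the union of the $c$-class of $c'$
and the $c'$-class of $c$. So at most one coset is essential.

Let $s,s'$ be two basis elements of $F^1_0$, and put
$$z=(s-1)^{-1}ds-(s'-1)^{-1}ds'\in V.$$
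This vector is nonzero. In the Cayley tree of $F^1_0$ it is a line, made of a
ray of powers of $s$ and a ray of powers of $s'$. Suppose that no coset is
essential. By Lemma \ref{classes}, each $f_\epsilon$ is then constant on $G^1$
outside one cusp. So it has the same value far out on both rays, and it pairs
to zero with $z$. These pairings are the coefficients of $z_0$, so $z=0$, a
contradiction.

Hence exactly one coset $uG^0$ is essential. Left multiplication by $G^1$
permutes the essential cosets, so $u^{-1}G^1u\subset G^0$. For any $u\in E$
with this property we have $ds=(1-s)du+u\,d(u^{-1}su)$, and so $z_0$ is
supported in $uG^0$. The property therefore determines the coset. It is shared
by $tut^{-1}$, so $u^{-1}tu\in G^0t$. Thus $u^{-1}\pi^1u\subset\pi^0$. By
symmetry $\pi^0$ embeds in $\pi^1$. Hyperbolic knot groups are co-Hopfian, so
$u^{-1}\pi^1u=\pi^0$.

By Mostow--Prasad rigidity this isomorphism is induced by a homeomorphism of
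the knot complements. By \cite{G-L} it sends $(t,\ell)$ to a conjugate of
$(t^{\pm1},\ell^{\pm1})$. Since it is a conjugation in $\Gamma$, the first sign
is $+$, and by (\ref{ell}) so is the second. The homeomorphism therefore
extends to $S^3$, preserving the orientations of $S^3$ and of the knots. Hence
$K_0$ and $K_1$ are isotopic. $\Box$\vskip 0.08in

Theorem \ref{main} needs hypotheses both on the diagram and on the polynomial.
Tying slice knots into the bands of a Seifert surface gives concordant knots
with the same Seifert form. There are also infinitely many alternating ribbon
knots of genus one.

\begin{corollary}\label{positive}
A positive knot with generic Alexander polynomial is the only positive knot in
its smooth concordance class.
\end{corollary}
\begin{proof}
The genus of a positive knot equals its smooth slice genus \cite{R}. So
smoothly concordant positive knots have the same genus, and
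Theorem \ref{main} applies.
\end{proof}

\begin{corollary}\label{symmetry}
Let $K$ be a positive or alternating knot with generic Alexander polynomial.
In the topological concordance group, and hence also in the smooth one:
\begin{itemize}
\item[(a)] $K$ is concordant to its reverse only if it is invertible;
\item[(b)] $K$ has order two only if it is negative amphicheiral;
\item[(c)] if $K$ is alternating, no two distinct mutants of $K$ are
concordant.
\end{itemize}
\end{corollary}
\begin{proof}
The reverse of $K$ and its reversed mirror image are homogeneous. Mutants of
alternating knots are alternating \cite{Me}. All these knots have the same
Alexander polynomial as $K$, and so the same genus.
\end{proof}

Cases of (a) and (c) have been obtained by computing Casson--Gordon invariants
or twisted Alexander polynomials. For instance, Herald, Kirk and Livingston
\cite{H-K-L} distinguished the 24 oriented mutants of the pretzel knot
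$P(3,7,9,11,15)$. Theorem \ref{main} requires no computation beyond $\Delta$.
It shows, for example, that $7_4$ and $9_2$, which share the polynomial
$4t^2-7t+4$, are not topologically concordant.

Our proof does not settle the conjecture for positive knots whose polynomial
is not generic. The main obstacle is Lemma \ref{length}, which fails for
connected sums. We expect the following extension of Theorem \ref{main}.

\begin{conjecture}
If two homogeneous knots are topologically concordant, and neither rational
Blanchfield form has a nonzero isotropic submodule, then the knots are
isotopic.
\end{conjecture}

\end{document}
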